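# The genealogy of populations under selection beyond the solvable case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $N$-particle front model of Brunet and Derrida, a zero-temperature directed polymer with $N$ transverse sites. Cortines proved that its genealogy converges to the Bolthausen–Sznitman coalescent when the disorder is Gumbel. We obtain this limit for every bounded density whose upper tail is comparable to a log-concave function. The time scale is $\log N$ for exponential tails, $(\log N)^2/(2\pi^2)$ for Gaussian disorder and $(\log N)^3/\pi^2$ for uniform disorder. The same proof applies to the branching random walk in which the $N$ rightmost particles are kept. For light-tailed displacement densities, it establishes the conjecture of Brunet, Derrida, Mueller and Munier that this genealogy is Bolthausen–Sznitman on the time scale $(\log N)^3$.

## 1. Introduction

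Under strong selection, an unusually fit individual can become the ancestor of a positive fraction of the population. Brunet, Derrida, Mueller and Munier [7, 8] predicted that such events make the genealogy universal. In a population of fixed size $N$ that moves as a pulled front, ancestral lines should merge according to the Bolthausen–Sznitman coalescent, generically after a time of order $(\log N)^3$.

They obtained this coalescent, on the scale $\log N$, in their solvable exponential model. Berestycki, Berestycki and Schweinsberg [2] proved the prediction on the scale $(\log N)^3$ for branching Brownian motion with absorption, where particles do not interact and their number varies. Schweinsberg [16] treated a Moran model whose mutation and selection parameters depend on $N$. For systems that keep the $N$ rightmost particles, Bérard and Gouéré [1] found the correction to the speed, and Maillard [13] found the fluctuations of the front in the Brownian case. The conjecture on their genealogy is recorded as open in [14], and we know of no later proof.

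We consider two models. In both, $\xi$ is a real random variable with density $f$, and for $\theta>0$ we put
$$\Lambda(\theta)=\log\mathbb E e^{\theta\xi},\qquad H(\theta)=\theta\Lambda'(\theta)-\Lambda(\theta).$$
The *polymer model* of Brunet and Derrida [6] is
$$X_j(t+1)=\max_{1\le i\le N}\{X_i(t)+\xi_{ij}(t+1)\},\qquad 1\le j\le N,\tag{1.1}$$
where the $\xi_{ij}(t)$ are independent copies of $\xi$. The maximizing index is the parent of $j$. Thus each individual has $k=N$ children before selection.

For Gumbel disorder, Cortines [11] showed that the generations of (1.1) are independent. He deduced the Bolthausen–Sznitman limit from a theorem on Wright–Fisher models with random weights, which Huillet and Möhle [12] later extended. For other laws this reduction is not available. The profile and the speed of the front were studied for some of them in [9, 10]. We make the following assumption.

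**(H)** *The density $f$ is bounded. There are $x_0$ with $\mathbb P(\xi>x_0)>0$, a log-concave function $f_0$ and a constant $C$ such that $C^{-1}f_0\le f\le Cf_0$ on $[x_0,\infty)$.*

Given $c_N\to0$ and $T>0$, sample $n$ individuals uniformly from generation $\lfloor T/c_N\rfloor$. Let $\Pi^{N,n}_t$ be the partition of $[n]=\{1,\dots,n\}$ according to their ancestors $t$ generations earlier. We say that *the genealogy is Bolthausen–Sznitman with rate $c_N$* if the finite-dimensional distributions of $(\Pi^{N,n}_{\lfloor s/c_N\rfloor};\,0\le s<T)$ converge to those of the Bolthausen–Sznitman $n$-coalescent, for all $n$, all $T$ and all initial configurations.

**Theorem 1.1.** *Assume (H). Define $\theta_N$ by $H(\theta_N)=\log N$, and let $\sigma_N^2=\theta_N^2\Lambda''(\theta_N)$. The genealogy of (1.1) is Bolthausen–Sznitman with the rate $c_N$ defined in (2.9), which is of order $\sigma_N^2/(\log N)^3$. Moreover:*

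*(a) If $\sigma_N=o(\log N)$, then $c_N\sim\pi^2\sigma_N^2/(\log N)^3$.*

*(b) If $f(x)\sim Ce^{-\beta x}$ as $x\to\infty$, with $C,\beta>0$, then $c_N\sim1/\log N$.*

Part (b) contains the Gumbel case. For Gaussian disorder $\sigma_N^2=2\log N$, so $c_N\sim2\pi^2/(\log N)^2$. Suppose that the support ends at $x^*<\infty$ and $f(x^*-x)\sim Cx^{a-1}$ as $x\downarrow0$, with $a\ge1$. Then $\sigma_N^2\to a$, so $c_N\sim\pi^2a/(\log N)^3$.

The second model is the *$N$-branching random walk* ($N$-BRW), called model A in [8]. Each individual has a fixed number $k\ge2$ of children, displaced by independent copies of $\xi$, and the $N$ rightmost children are kept.

**Theorem 1.2.** *Assume that $H(\theta_0)=\log k$ for some $\theta_0>0$, and that $(1+e^{\theta_1x})f(x)$ is bounded for some $\theta_1>\theta_0$. Then the genealogy of the $N$-BRW is Bolthausen–Sznitman with rate*
$$c_N\sim\frac{\pi^2\theta_0^2\Lambda''(\theta_0)}{(\log N)^3}.$$

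Convergence in the usual Skorokhod topology fails in general: when $k=2$, three lines cannot merge in one generation. In the Gumbel case the ancestral process is a Markov chain, and the two modes of convergence are equivalent. We do not treat lattice laws or continuous-time models.

We use the sums $Y$ and $Z$ of [2], the cutoff picture of [5], and the link between stable laws and the coalescent that underlies [3]. Two further observations allow us to avoid a precise description of the front. First, over a period much longer than the relaxation time, selection at the back multiplies all families by almost the same factor, which cancels from their proportions. Second, translation invariance alone forces the family sizes to be approximately stable.

Section 2 collects facts on the coalescent and on a tilted random walk. Section 3 locates the front. Section 4 compares the population with a branching random walk, and Section 5 proves both theorems. Two technical lemmas are proved in the Appendices.

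## 2. Coalescent processes and tilted random walks

Throughout, $N$ is large and
$$L=\log N,\qquad \Delta=(\log L)^2,\qquad D=\Delta^4,\qquad \varepsilon=L^{-1/4}.$$
Constants $c,C>0$ do not depend on $N$, and $\asymp$ means comparable up to constants. We write $u\lesssim v$ or $u=O^*(v)$ if $|u|\le\Delta^Cv$. A quantity is *negligible* if it is $O(e^{-cD})$. It remains so after multiplication by $L^C$ or $e^{C\Delta^3}$. "With high probability" (w.h.p.) means with probability tending to one, uniformly over the initial states considered.

### 2.1. The Bolthausen–Sznitman coalescent

In this coalescent, any given $j$ blocks out of $b$ merge at rate $\int_0^1u^{j-2}(1-u)^{b-j}du$. Its block frequencies at time $s>0$ are distributed as the normalized jumps on $[0,1]$ of a stable subordinator of index $\alpha=e^{-s}$ [4, 15].

For a probability vector $p=(p_a)_{a\le q}$, let $W^*_a$ be independent with $\mathbb Ee^{-\lambda W_a^*}=e^{-p_a\lambda^\alpha}$. Writing $|\cdot|$ for the $\ell^1$ norm, define
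$$\mathcal T_s\varphi(p)=\mathbb E\varphi(W^*/|W^*|).\tag{2.1}$$
Give the blocks at time $s$ independent types with law $p$. If $\varphi(p)=p_{a_1}\cdots p_{a_n}$, then $\mathcal T_s\varphi(p)$ is the probability that $1,\dots,n$ receive the types $a_1,\dots,a_n$. Hence $(\mathcal T_s)$ is a continuous contraction semigroup on the polynomials of degree at most $n$ on the simplex.

### 2.2. The tilted walk in an interval

Let $\rho$ be the density of $\theta(\xi-\Lambda'(\theta))$ under the law $e^{\theta x-\Lambda(\theta)}f(x)dx$. It has mean zero and variance $\sigma^2=\theta^2\Lambda''(\theta)$. In the polymer model we let $\theta$ range over $\{L/2\le H\le L\}$. In the $N$-BRW it ranges over a small fixed neighborhood of $\theta_0$.

**Lemma 2.1.** *Uniformly in $\theta$,*
$$c\le\sigma\le CL,\qquad \rho(w)\le C\sigma^{-1}e^{-c|w|/\sigma}.\tag{2.2}$$
*In the polymer model, $H$ increases from $0$ to $\infty$, and*
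$$\rho\ge c/\sigma\ \text{ on }[-c\sigma,c\sigma],\qquad e^{-w}\rho(w)\ge c/\sigma\ \text{ on }[-L/3,0].\tag{2.3}$$

*Proof.* See Appendix A. ∎

Let $J$ be a closed interval of length $|J|\in[L/2,2L]$. Let $Q(x,y)=\rho(y-x)$ on $J\times J$, with iterates $Q^t$, and put $d(x)=\sigma+\operatorname{dist}(x,J^c)$.

**Lemma 2.2.** *There is an integer $\tau\asymp L^2/\sigma^2$ such that, for all such $J$, all $x,y\in J$ and $t\ge1$,*
$$Q^t(x,y)\le\frac{Cd(x)d(y)}{(\sigma\sqrt t+|x-y|)^3},\qquad Q^\tau(x,y)\ge\frac{c\,d(x)d(y)}{L^3}.\tag{2.4}$$

*Proof.* See Appendix B. ∎

The operator $Q$ is compact on $C(J)$. By the Krein–Rutman theorem, its spectral radius $\gamma=\gamma(|J|)\le1$ has a positive eigenfunction $g=g_J$. We normalize it by $\int g=L$ and extend it by zero. The left eigenfunction $\tilde g$ is the reflection of $g$ in the midpoint of $J$. Define a Markov kernel and its invariant density by
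$$K(x,y)=\frac{Q(x,y)g(y)}{\gamma g(x)},\qquad \nu=\frac{g\tilde g}{\int g\tilde g}.$$
Since $Q^\tau(x,y)\asymp d(x)d(y)/L^3$ and $\int d\asymp L^2$, we have
$$g\asymp d/L,\qquad \gamma^\tau\asymp1,\qquad \nu\asymp d^2/L^3,\qquad K^\tau(x,y)\asymp\nu(y).\tag{2.5}$$
Together with (2.4), this gives, for $t\geq1$,
$$K^t(x,y)\le C\nu(y)\qquad\text{if }t\ge\tau\text{ or }|x-y|\ge L/10.\tag{2.6}$$

**Lemma 2.3.** *Let $u_t$ and $s$ be functions on $J$ with $|u_0|\le1$ and $|u_{t+1}-Ku_t|\le s$. Then*
$$|u_t-\nu(u_t)|\le Ce^{-ct/\tau}+\sum_{0\le j<\tau}K^js+C\tau\nu(s).$$

*Proof.* By (2.5) and Doeblin's argument, $|K^jv-\nu(v)|\le Ce^{-cj/\tau}\nu(|v|)$ for $j\ge\tau$. Apply this to the terms with $j\geq\tau$ in $u_t=K^tu_0+\sum_{j<t}K^j(u_{t-j}-Ku_{t-j-1})$, and to $K^tu_0$. Bound the other terms directly. ∎

**Lemma 2.4.** *Let $J'$ be obtained from $J$ by removing an end interval $J_0$ of length $r\le1$, with both lengths in $[L/2,2L]$. Then $\|g_{J'}-g_J\|_1\le Cr$, and $g_{J'}/g_J=1+O(r/L)$ at distance at least $L/10$ from $J_0$. Moreover, $\kappa=(\log\gamma)'$ exists and*
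$$\kappa(\ell)\asymp\sigma^2/L^3,\qquad|\log\kappa(\ell)-\log\kappa(\ell')|\le C|\ell-\ell'|/L.\tag{2.7}$$

*Proof.* The ratio $u=g_{J'}/g$ is bounded, and $\nu(u)\asymp1$. With $\gamma_1=\gamma(|J'|)$, it satisfies $Ku=(\gamma_1/\gamma)u+\mathbf 1_{J_0}Ku$. Integrating gives
$$(1-\gamma_1/\gamma)\,\nu(u)=\nu(\mathbf 1_{J_0}Ku)\le Cr/(\tau L).\tag{2.8}$$
Lemma 2.3, applied to a constant sequence, yields
$$|u-\nu(u)|\le C\sum_{t<\tau}K^t\mathbf 1_{J_0}+Cr/L .$$
By (2.6), this is $O(r/L)$ at distance at least $L/10$ from $J_0$.

For $y\in J_0$ and $t\geq1$, (2.4) gives $\int Q^t(x,y)dx\le Ct^{-1/2}$. Hence $\int gK^t\mathbf 1_{J_0}\le Cr\sigma L^{-1}(1+t)^{-1/2}$ for $t<\tau$. Summing, $\int g|u-\nu(u)|\le Cr$. Since $\int gu=\int g=L$, we get $\nu(u)=1+O(r/L)$. This proves the claims on $g_{J'}$.

Let $J=[0,\ell]$ and $r\to0$. Then $Ku\to1$ uniformly, so by (2.8) the left derivative of $\log\gamma$ is $\kappa(\ell)=g(0)g(\ell)/\int g\tilde g$. Apply the estimates just proved, removing $J_0$ from either end. They show that each of the three factors changes by a factor $1+O(r/L)$ when $\ell$ decreases by $r$. This gives (2.7). Finally, $\log\gamma$ is Lipschitz with a continuous left derivative, so it is $C^1$. ∎

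### 2.3. The time scale

By (2.5), $0\le-\log\gamma(L)\le C\sigma^2/L^2$. The density $\rho$ depends continuously on $\theta$ in $L^1$, and the spectral radius is continuous on compact operators. By the intermediate value theorem we can therefore fix $\theta$, for the rest of the paper, so that the first equality below holds. We then define $c_N$ by the second:
$$H(\theta)=\log k+\log\gamma(L),\qquad c_N=\kappa(L).\tag{2.9}$$
Note that $\tau c_N\asymp1/L$ and $cL^{-3}\le c_N\le C/L$.

We check the asymptotics stated in the theorems. We have $dH/d\log\theta=\sigma^2$, and $d\sigma^2/d\log\theta=2\sigma^2+\theta^3\Lambda'''=O(\sigma^3)$ by (2.2). Thus $|d\sigma/dH|\le C$. Since $H(\theta)=\log k+O(\sigma^2/L^2)$, it follows that $\sigma\sim\sigma_N$ in the polymer model and $\sigma^2\to\theta_0^2\Lambda''(\theta_0)$ in the $N$-BRW.

Suppose that $\sigma=o(L)$. For $J=[0,\ell]$ and $s(x)=\sin(\pi x/\ell)$, Taylor's formula and (2.2) give
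$$Qs(x)=\Big(1-\frac{\pi^2\sigma^2}{2\ell^2}\Big)s(x)+O\Big(\frac{\sigma^3}{L^3}+\frac\sigma Le^{-cd(x)/\sigma}\Big).$$
Integrating against $\tilde g$, we find $\gamma(\ell)=1-\pi^2\sigma^2/(2\ell^2)+O(\sigma^3/L^3)$. On the other hand, (2.7) gives
$$\log\gamma(L)-\log\gamma((1-\delta)L)=\delta Lc_N(1+O(\delta)).\tag{2.10}$$
Letting $N\to\infty$ and then $\delta\to0$, we obtain $c_N\sim\pi^2\sigma^2/L^3$.

Suppose that $f(x)\sim Ce^{-\beta x}$. Under the tilted law, $(\beta-\theta)\xi$ converges in total variation to a standard exponential variable, and its mean converges too. Also $H(\theta)\sim\beta/(\beta-\theta)$. Hence $L\rho(Lu)\to e^{-1-u}\mathbf 1_{u>-1}$ in $L^1$. On $[0,s]$ with $1/2\le s\le1$ the limiting kernel has rank one, so $\gamma(sL)\to s/e$. Now (2.10) gives $Lc_N\to1$.

## 3. The position of the front

Put $x_i(t)=\theta(X_i(t)-t\Lambda'(\theta))+\text{const}$. Before selection, the displacements of the children of one individual have intensity
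$$\psi(w)=Ae^{-w}\rho(w),\qquad A=1/\gamma(L)\in[1,C].$$
Write $P\varphi(x)=\int\varphi(x+w)\psi(w)dw$, and set
$$h_J(x)=e^xg_J(x)/N,\qquad\Gamma_J=A\gamma(|J|).$$
Then $Ph_J=\Gamma_Jh_J$ on $J$, and $|\log\Gamma_J|\le Cc_N\big||J|-L\big|$. Define
$$Y_t=\frac1N\sum_ie^{x_i(t)},\qquad Z^J_t=\sum_ih_J(x_i(t)),\qquad U_t(y)=\frac1N\#\{i:x_i(t)>y\}.$$
Let $\mathcal F_t$ be the past up to time $t$, and let $\bar U_t=U_t*\psi$. Then $N\bar U_t(y)$ is the conditional mean number of children above $y$ before selection, and $\bar U_t(y)\le AY_te^{-y}$.

*Upper estimates.* Let $J=[y_-,y_+]$, and let $\zeta$ be the first time an individual lies above $y_+$. There are at most $N$ individuals below $y_-$. Hence, on $\{\zeta>t\}$,
$$\begin{gathered}\mathbb E[Z^J_{t+1}|\mathcal F_t]\le\Gamma_JZ^J_t+Ce^{y_-},\qquad Y_t\le e^{y_-}+CLZ^J_t,\\ \mathbb P(\zeta=t+1|\mathcal F_t)\le ANe^{-y_+}Y_t.\end{gathered}\tag{3.1}$$

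*Lower estimates.* Let $\Phi(u)=1-e^{-u}$ in the polymer model and $\Phi(u)=\min(u,1)$ in the $N$-BRW. W.h.p., for all $t\le L^4$ and all $y$,
$$U_{t+1}(y)\ge(1-L^{-5})\Phi(\bar U_t(y))-L^{12}/N.\tag{3.2}$$
Indeed, given $\mathcal F_t$, $NU_{t+1}(y)$ is a sum of independent Bernoulli variables, capped at $N$. The mean of this sum is continuous in $y$ and is at least $N\Phi(\bar U_t(y))$. For each integer in $[L^{12}/2,N-1]$, apply Chernoff's bound at the largest $y$ where the mean equals that integer. Each failure probability is at most $e^{-L^2/4}$. Monotonicity in $y$ gives (3.2).

Given $0\le v_0\le U_0$ supported in $J$, let $v_{t+1}=(1-L^{-5})\mathbf 1_J\,(v_t*\psi)$. The function $\Phi$ is nondecreasing and $1$-Lipschitz, and $\Phi(u)\ge u-u^2/2$. Induction in (3.2) therefore gives
$$U_t\ge v_t-e_t,\qquad\text{where }e_0=0,\quad e_{t+1}=\mathbf 1_J\,\big(e_t*\psi+v_{t+1}^2+L^{12}/N\big).\tag{3.3}$$
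We will use the identity $e^y(v*\psi)(y)=A\int e^xv(x)Q(x,y)dx$, valid for $y\in J$ and $v$ supported in $J$.

**Lemma 3.1.** *Fix $T$ and let $t_*=\tau+\lceil3\Delta\rceil$. If $Y_0=1$, then w.h.p. $|\log Y_t|\le\Delta^3$ for all $t\in[t_*,T/c_N]$.*

*Proof.* We show that w.h.p. $|\log Y_t|\le5\Delta^2$ on $[t_*,\delta/c_N]$, for a small constant $\delta$. Since $t_*c_N\to0$, a bounded number of applications of the Markov property then gives the lemma. Choose $\delta$ so that $|\log\Gamma_J^t|\le\Delta/2$ whenever $t\le\delta/c_N$ and $\big||J|-L\big|\le2\Delta$.

With $J=[0,L+\Delta]$, (3.1) gives $\mathbb E[Y_t;\zeta>t]\le L^Ce^{\Delta/2}$. So w.h.p. $\zeta>\delta/c_N$ and $Y_t\le e^\Delta$ throughout.

For the lower bound, we first claim that if one individual lies above $y$, then w.h.p., $\lceil3\Delta\rceil$ generations later, at least $e^{2\Delta}$ individuals lie above $y-\Delta\lceil3\Delta\rceil$. In the polymer model, (2.3) gives
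$$\int_{-\Delta}^0\psi\ge c\sigma^{-1}\max\big(\Delta,e^{\min(\Delta,c\sigma)}-1\big)\ge c\sqrt\Delta.$$
Thus $M=2^j\le e^{C\Delta}$ individuals above a level produce at least $2M$ individuals above that level minus $\Delta$, except with probability $e^{-cM\sqrt\Delta}$. Summing over $j$ proves the claim. In the $N$-BRW, the number of individuals above $y-t\Delta$ dominates, during this period, a Galton–Watson process with offspring law $\mathrm{Bin}(k,1-o(1))$. Its variance is $o(1)$ times its squared mean, and $k^3>e^2$. The claim follows from Chebyshev's inequality.

For some $j$, the $j$th largest initial position satisfies $je^{x_{(j)}}\ge N/(1+L)$. Use the claim if $j<e^{2\Delta}$. In either case we obtain, at time $0$ or $\lceil3\Delta\rceil$, numbers $u$ and $y^*$ with
$$U(y^*)\ge u,\qquad e^{2\Delta}/N\le u\le e^{-2\Delta},\qquad ue^{y^*}\ge e^{-4\Delta^2}.$$
Restart time there, and translate space so that $ue^{y^*}=1$. Apply (3.3) with $J=[\Delta,L-\Delta]$ and $v_0=u\mathbf 1_{[y^*-1,y^*]}$. Here $\Gamma_J\le1$, so $A^t\int Q^t(x,y)dx\le CL$. It follows that $e^yv_t\le L^C$, and then that $e^ye_t\le L^Ce^{-\Delta}$.

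For $\tau\le t\le\delta/c_N$, (2.5) gives $e^yv_t\ge cL^{-3}e^{-\Delta/2}$ on $J$. Hence $Y_t\ge e^yU_t(y)\ge e^{-\Delta}$. Translating back gives $Y_t\ge e^{-5\Delta^2}$. ∎

To treat a uniform sample we need a sharper lower bound on the position of a typical individual.

**Lemma 3.2.** *There is a constant integer $j_0$ with the following property. If $|\log z|\le3\Delta^3$ and*
$$N^{-1}\sum_ie^{x_i(0)}\mathbf 1_{[L/3,2L/3]}(x_i(0))\ge z,$$
*then w.h.p. $U_{\tau+j_0}(y_*)=1-o(1)$, where $e^{y_*}=z\sigma/(L^2\Delta)$.*

*Proof.* We can choose $0\le v_0\le U_0$, supported in $[L/3-1,2L/3]$, with $\int e^yv_0=z/2$. Let $M$ be a large constant. Put $e^{y_1}=Mz\sigma/L^2$ and $J=[y_1,L-D]$. By (2.4), for $1\le t\le\tau$ we have $e^yv_t(y)\le Cz$ on $J$, and
$$v_t(y)\le\frac CM e^{y_1-y}\frac{d(y)}\sigma\quad(y_1\le y\le L/5),\qquad v_\tau(y)\ge\frac cMe^{y_1-y}\frac{d(y)}\sigma\quad(y\in J).$$
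In $e^ye_\tau(y)$, the sources $L^{12}/N$ and $v_t^2\mathbf 1_{(L/5,\infty)}$ contribute a negligible amount. For the remaining source, use $Q^j(x,y)\le Cd(x)d(y)\sigma^{-3}j^{-3/2}$ and $\int_J e^{y_1-x}d(x)^3dx\le C\sigma^3$. This gives
$$e^ye_\tau(y)\le\frac C{M^2}e^{y_1}\frac{d(y)}\sigma\Big(1+\sum_{j\ge1}j^{-3/2}\Big)+O(e^{-cD}).$$
Fix $M$ large. Then (3.3) and monotonicity give $U_\tau(y)\ge c\min(1,e^{y_1-y})$ for all $y\le L-D$.

Put $r=y_1-y_*=\log(M\Delta)$, which tends to infinity. In the polymer model,
$$\bar U_\tau(y_*)\ge c\int_{-L/3}^0\min(1,e^{r+w})\psi(w)dw\ge c\sqrt r.$$
For the last inequality, use (2.3) on $[-r,0]$ if $\sigma\le\sqrt r$, and on $[-c\sigma,-c\sigma/2]$ otherwise. Now (3.2) gives the result with $j_0=1$.

In the $N$-BRW, fix $r_0$ with $\int_{-r_0}^\infty\psi\ge3/2$. By (3.2), $U_{t+1}(y-r_0)\ge\min(1,\frac32U_t(y))-o(1)$. A bounded number of steps from $y_1$ gives the result. ∎

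## 4. Relation with a branching random walk

From now on we use the interval $I$, with back layer $B$ and leading edge $E$:
$$I=[-D,L+D],\qquad B=[-D,D],\qquad E=[L-2D,L+D].$$
The symbols $g,h,\Gamma,K,\nu,Z$ refer to $I$. Let $V=\sum_{t=0}^\tau K^t\mathbf 1_{B\cup E}$. By (2.5), $\nu(B\cup E)\lesssim c_N$ and $\nu(V)\lesssim1/L$.

A *block length* is an integer $m$ with $\varepsilon\le mc_N\le3\varepsilon$. Then $m/\tau\asymp L^{3/4}$ and $\Gamma^m=1+O^*(\varepsilon)$. A finite configuration $(x_i)$ in $I$ is *balanced* if $Z=\sum h(x_i)$ satisfies
$$|\log Z|=O(\Delta^3),\qquad\sum_ih(x_i)V(x_i)\le\varepsilon^2Z.$$

Start a branching random walk from a balanced configuration, with $k$ children per particle and no selection, and kill the particles that leave $I$. The particles carry hereditary types $a\in[q]$, where $q$ is fixed. Give a particle at $x$ in generation $t$ the weight $\Gamma^{-t}h(x)/Z$. Outside $E$, each weight is at most $e^{-D}$.

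Let $\bar\mu_t^a$ be the weighted point measure of type $a$. Put $\mu_0=\sum_a\bar\mu^a_0$ and $p_a=\bar\mu_0^a(I)$. Then $\mathbb E[\bar\mu^a_{t+1}|\mathcal F_t]=\bar\mu^a_tK$. By balance and (2.6),
$$\sum_{t\le m}\mu_0K^t(B\cup E)\lesssim\varepsilon,\qquad\sup_{t\geq0,\,x\in E}K^t(x,B)+\sup_{t\geq0,\,x\in B}K^t(x,E)\lesssim c_N.\tag{4.1}$$
Suppose that $|u_0|\le1$ and $|u_{t+1}-Ku_t|\le\mathbf 1_E+K\mathbf 1_B+e^{-D}$. Then Lemma 2.3 gives
$$|u_t-\nu(u_t)|\lesssim V+1/L\qquad\text{for }t\ge m/2.\tag{4.2}$$

### 4.1. Selection acts as a common factor

A *pruning* retains, in an adapted way, all initial particles and some of the children of retained particles. It is *admissible* if each generation of retained children, after a modification of negligible expected total weight, satisfies the following conditions given $\mathcal F_t$.

(i) For a retained particle $u$ at $x$, the mean weighted measure of its retained children is the weight of $u$ times $K(x,y)G^u_t(y)dy$, with $0\le G_t^u\le1$. There is an $\mathcal F_t$-measurable function $G_t:I\to[0,1]$, equal to $1$ outside $B$, such that $|G^u_t(y)-G_t(y)|\le e^{-D/3}$ unless $(x,y)\in E\times B$.

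(ii) For every bounded function $\varphi$, the sum of $\varphi$ over the retained children of a given type has variance at most the mean of the corresponding sum of $\varphi^2$.

Let $\mu^a_t$ be the weighted measure of the retained particles of type $a$.

**Proposition 4.1.** *Consider an admissible pruning, a balanced initial configuration and a block length $m$.*

*(a) There is a random variable $R$ with $0\le1-R\lesssim\varepsilon$ such that, for all $a$,*
$$\mathbb E|\bar\mu_m^a(I)-p_a|\lesssim\varepsilon,\qquad\mathbb E|\mu^a_m(I)-R\bar\mu_m^a(I)|\lesssim\varepsilon^2.$$
*If the $G_t$ are deterministic, so is $R$.*

*(b) Let $0\le\varphi\le1+c_N^{-1}\mathbf 1_B$ be deterministic. There is a random variable $R_\varphi$ such that $\mathbb E|\mu_m^a(\varphi)-p_aR_\varphi|\lesssim\varepsilon$ for all $a$. If $\varphi\le1$, then $|R_\varphi-\nu(\varphi)|\lesssim\varepsilon$.*

*Proof.* Fix $a$ and let $K_t(x,y)=K(x,y)G_t(y)$. Up to an error of negligible expected total variation,
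$$\mu^a_t=\mu^a_{t-1}K_{t-1}+\eta_t+\eta'_t+\chi_t.$$
Here $\eta_t$ and $\eta_t'$ are the conditionally centered parts on $E$ and on $I\setminus E$. The term $\chi_t$ comes from the exceptional pairs in (i), so it is supported in $B$ and $|\chi_t|\le(\mathbf 1_E\mu^a_{t-1})K$. Also $\mathbb E|\eta_t|(E)\le2\mu_0K^t(E)$.

Put $w_m=\varphi$, $w_t=K_tw_{t+1}$ and $R_\varphi=\nu(w_0)$. These depend on the future, but not on $a$. Up to a negligible error in $L^1$, we have the pathwise identity
$$\mu^a_m(\varphi)=\mu^a_0(w_0)+\sum_{t=1}^m(\eta_t+\eta_t'+\chi_t)(w_t).\tag{4.3}$$

By (ii) and the bound on the weights, $\mathbb E|\eta_t'(v)|\le e^{-D/2}\|v\|_\infty$ for deterministic $v$. This applies to $w_m$. For $t<m$,
$$|\eta'_t(w_t)|\le\|\varphi\|_\infty\int_I|\eta'_t(K(\cdot,y))|\,dy,$$
and $K\le CL$. So the $\eta'$ terms are negligible, despite the dependence on the future.

We have $w_t\le K^{m-t}\varphi$. Hence $w_t\lesssim1$ for $t\le m-\tau$, and for earlier times $|w_t-Kw_{t+1}|\lesssim K\mathbf 1_B$. By (4.2) and balance,
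$$\mu_0^a(w_0)=p_aR_\varphi+O^*(\varepsilon^2).\tag{4.4}$$
By (4.1), $w_t$ and $Kw_t$ are $O^*(1)$ on $E$ for every $t$. The $\eta$ and $\chi$ terms in (4.3) therefore have total $L^1$ norm $O^*(\varepsilon)$. Finally, $|\nu(w_t)-\nu(w_{t+1})|\le\|\varphi\|_\infty\nu(B)$. This proves (b).

For (a), take $\varphi=1$ and $R=R_1$. On $E$ we have $0\le 1-w_t\le\sum_{j\le m}K^j\mathbf 1_B\lesssim\varepsilon$. Moreover $|\chi_t|(I)\lesssim c_N\mu^a_{t-1}(E)$. Thus, with errors measured in $L^1$,
$$\mu^a_m(I)=p_aR+\sum_t\eta_t(E)+O^*(\varepsilon^2),\qquad\bar\mu^a_m(I)=p_a+\sum_t\bar\eta_t(E)+O^*(\varepsilon^2),$$
where the second formula is the case of no pruning. It gives the first estimate in (a).

Up to negligible errors, particles are pruned only in $B$. So (4.1) gives
$$\mathbb E(\bar\mu^a_t-\mu^a_t)(E)\le\sum_{s\le t}\mu_0K^s(B)\sup_{x\in B}K^{t-s}(x,E)+O(e^{-cD})\lesssim\varepsilon c_N.$$
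Centering at most doubles an $L^1$ norm, so $\sum_t\mathbb E|\bar\eta_t(E)-\eta_t(E)|\lesssim\varepsilon^2$. Therefore
$$\mu^a_m(I)-R\bar\mu^a_m(I)=(1-R)(\bar\mu_m^a(I)-p_a)+O^*(\varepsilon^2)=O^*(\varepsilon^2)$$
in $L^1$. ∎

### 4.2. Family sizes are approximately stable

**Proposition 4.2.** *For a balanced configuration and a block length $m$, let $\alpha=e^{-mc_N}$. There is a deterministic $b_0=1+O^*(\varepsilon)$ such that the independent variables $W_a=\bar\mu^a_m(I)/b_0$ satisfy, for each fixed $\lambda>0$,*
$$-\log\mathbb Ee^{-\lambda W_a}=p_a\lambda^\alpha+O^*(\varepsilon^2).$$

*Proof.* In a branching random walk without killing, let $S_J$ be the sum of $h_J$ over the particles of generation $m$ whose ancestral path stays in $J$. For one initial particle at $x$, put $\mathcal L(x,\lambda)=-\log\mathbb E_xe^{-\lambda S_I}$. In Steps 1 and 2 we allow $|\log\lambda|=O(\Delta^3)$.

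*Step 1: dependence on $x$.* We have $1-e^{-\mathcal L}=u_m$, where
$$u_0=1-e^{-\lambda h},\qquad u_{t+1}=\mathbf 1_I\big(1-(1-Pu_t/k)^k\big).$$
On $I$, $Pu_t-(Pu_t)^2\le u_{t+1}\le Pu_t$. So $v_t=u_t/(\lambda\Gamma^th)$ takes values in $[0,1]$, and both $1-v_0$ and $Kv_t-v_{t+1}$ lie between $0$ and $\mathbf 1_E+e^{-D}$. In particular $\nu(v_m)=1+O^*(\varepsilon)$.

Jensen's inequality gives $\mathcal L\le\lambda\Gamma^mh$, and $0\le\mathcal L-u_m\le\min(\mathcal L,\mathcal L^2)$. With $b(\lambda)=\Gamma^m\nu(v_m)$, (4.2) now yields
$$\mathcal L(x,\lambda)=\lambda h(x)\big(b(\lambda)+O^*(V(x)+1/L)\big),\qquad b(\lambda)=1+O^*(\varepsilon).\tag{4.5}$$

*Step 2: dependence on $\lambda$.* We claim that for $0\le r\le1$,
$$b(\lambda e^r)=b(\lambda)-rmc_N+O^*(\varepsilon^2).\tag{4.6}$$
Start $M=\lceil1/(\lambda h(x))\rceil$ particles at $x=L/2$. Then $M\lambda h(x)-1$ is negligible. By (2.6), $V\lesssim1/L$ on $[x-1,x]$, so this configuration is balanced.

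We have $h_{I+r}(y)=e^rh(y-r)$. By translation invariance, (4.5) and Lemma 2.4,
$$\begin{aligned}-\log\mathbb Ee^{-\lambda S_{I+r}}&=M\mathcal L(x-r,\lambda e^r)=b(\lambda e^r)+O^*(1/L),\\-\log\mathbb Ee^{-\lambda S_I}&=b(\lambda)+O^*(1/L).\end{aligned}\tag{4.7}$$

We next compare $S_{I+r}$ and $S_I$ directly. Let $I'=I\cap(I+r)$, and let $S'$ be the sum of $h$ over the particles of generation $m$ whose path stays in $I'$. Killing on $I\setminus I'$ is an admissible pruning with deterministic $G_t$. So $\lambda\mathbb E|S'-RS_I|\lesssim\varepsilon^2$ for a deterministic $R$. By (2.6) and Lemma 2.4,
$$\lambda\mathbb E|S'-S_{I'}|\le C\nu(|1-g_{I'}/g|)\le CL^{-1}\|g-g_{I'}\|_1\le C/L.\tag{4.8}$$
Since $\mathbb ES_J=M\Gamma_J^mh_J(x)$, taking expectations identifies $R$:
$$R=(\Gamma_{I'}/\Gamma)^m+O^*(\varepsilon^2)=1-rmc_N+O^*(\varepsilon^2).$$

The expected number of paths that first leave $I$ through its upper end by time $m$ is at most $CmLe^{-D}/\lambda$, which is negligible. If there is no such path, $S_{I+r}$ and $S'$ are sums over the same particles. As in (4.8), replacing $h$ by $h_{I+r}$ in $\lambda S'$ costs $O(1/L)$ in $L^1$. Finally, $\mathbb E|\lambda S_I-1|\lesssim\varepsilon$ by Proposition 4.1. Hence
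$$\mathbb Ee^{-\lambda S_{I+r}}=\mathbb Ee^{-\lambda RS_I}+O^*(\varepsilon^2)=e^{rmc_N}\mathbb Ee^{-\lambda S_I}+O^*(\varepsilon^2).$$
Together with (4.7), this proves (4.6).

*Step 3.* Return to the given configuration and fix $\lambda$. Put $b_1=b(1/Z)$ and $b_0=\Gamma^{-m}b_1$. Sum (4.5), with parameter $\lambda/(b_1Z)$, over the initial particles of type $a$. Using (4.6) a bounded number of times, we get
$$-\log\mathbb Ee^{-\lambda W_a}=p_a\lambda(1-mc_N\log\lambda)+O^*(\varepsilon^2)=p_a\lambda^\alpha+O^*(\varepsilon^2).\qquad∎$$

### 4.3. Embedding the population

Return to either $N$-particle model. Call an individual *regular* if its ancestral path since time $0$ stays in $I$.

**Lemma 4.3.** *Suppose that $|\log Y_0|\le\Delta^3$, and let $m$ be a block length. Then $|\log Z_0|\le2\Delta^3$. There is an admissible pruning such that, outside an event of negligible probability, the following hold for all $t\le m$:*

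- *the retained particles are the regular individuals;*
- *the sum of $h$ over the other individuals is negligible;*
- *$Y_t\le e^{D/2}$.*

*Proof.* No initial individual lies above $I$, so $c(Y_0-e^{-D})/L\le Z_0\le CY_0$. By (3.1) with $J=I$, we have $\mathbb E[Y_t;\zeta>t]\le e^{3\Delta^3}$. Hence $\zeta>m$ and $\max_{t\le m}Y_t\le e^{D/2}$, outside an event of negligible probability. The first inequality in (3.1) also applies to the sum of $h$ over the irregular individuals. This sum starts from zero, so its mean on $\{\zeta>t\}$ is at most $Cte^{-D}$.

Construct the branching random walk by giving each regular individual its actual $k$ children. The descendants of discarded children use fresh randomness. Retain the selected children until the first $t$ with $Y_t>e^{D/2}$, and stop pruning from then on. It remains to check admissibility when $Y_t\le e^{D/2}$.

*The polymer model.* Let $F$ be the distribution function of a rescaled displacement, so that $1-F(w)\le Ae^{-w}/N$. A child of $i$ at $y$ is selected with probability $G_t^i(y)=\prod_{l\ne i}F(y-x_l)$. For $y>D$ we have $1-G_t^i(y)\le\bar U_t(y)\le Ae^{-D/2}$. On $B$, put $G_t(y)=\prod_lF(y-x_l)$. If $x_i\notin E$, then $0\le G_t^i(y)-G_t(y)\le1-F(y-x_i)\le Ae^{-D}$. This proves (i). The indices $j$ in (1.1) are conditionally independent, and each contributes at most one child. This proves (ii).

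*The $N$-BRW.* Choose $y_t$ with $\bar U_t(y_t)=1$. Then $y_t\le D/2+C$. The children above $y_t$ satisfy (i) and (ii), with $G_t=\mathbf 1_{(y_t,\infty)}$. Their number has mean $N$ and variance at most $N$. So they differ from the $N$ rightmost children by at most $\sqrt N$ particles on average. These particles lie below $D$, unless more than $N$ children exceed $D$. By Chernoff's bound that has probability at most $e^{-N}$. The expected weight of the modification is thus at most $e^{2D}(N^{-1/2}+kNe^{-N})$, which is negligible. ∎

## 5. Proof of Theorems 1.1 and 1.2

A state of the population is *good* if $|\log Y|\le\Delta^3$ and $\sum_ih(x_i)V(x_i)\le\varepsilon^2Z$. Its restriction to $I$ is then balanced. Given hereditary types, let $p_a(t)$ be the fraction of $Z_t$ carried by type $a$. If $Z_t=0$, let $p(t)$ be any probability vector.

**Proposition 5.1.** *Let $\varphi$ be a polynomial. Uniformly over good initial states, initial types and block lengths $m$,*
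$$\mathbb E\varphi(p(m))=\mathcal T_{mc_N}\varphi(p(0))+o(\varepsilon),\qquad\mathbb P\Big(\sum_i(hV)(x_i(m))>\varepsilon^2Z_m\Big)=o(\varepsilon).$$

*Proof.* Take $W$ from Proposition 4.2 and $W^*$ from (2.1), with $s=mc_N$. The mixed moments of $(e^{-W_a})_a$ and $(e^{-W_a^*})_a$ agree up to $o(\varepsilon)$. For each of these vectors, the difference from $(e^{-p_a})_a$ has mean and second moment $O(\varepsilon)$. By Taylor's formula, the expectations of a $C^2$ function of the two vectors differ by at most $C\varepsilon$ times its $C^2$ norm. Polynomials are dense in $C^2([0,1]^q)$, so
$$\mathbb E\Psi(W)=\mathbb E\Psi(W^*)+o(\varepsilon)\tag{5.1}$$
for every smooth, compactly supported $\Psi$ on $[0,\infty)^q$.

The variable $|W^*|$ has Laplace transform $e^{-\lambda^\alpha}$. Therefore, for fixed $M\ge2$,
$$\begin{aligned}\mathbb P(|W^*|<2/3)&\le\exp\big(\tfrac23\varepsilon^{-1}-\varepsilon^{-\alpha}\big)=o(\varepsilon),\\ \mathbb P(|W^*|>M)&\le C\,\mathbb E\big(e^{-1/M}-e^{-|W^*|/M}\big)^2\le C\varepsilon/M+o(\varepsilon).\end{aligned}$$
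Take a smooth cutoff that equals $1$ on $\{2/3\le|w|\le M\}$ and vanishes outside $\{1/2<|w|<2M\}$. Apply (5.1) to it and to its product with $\varphi(w/|w|)$, and then let $M\to\infty$. We obtain
$$\mathbb P(|W|\le1/2)=o(\varepsilon),\qquad\mathbb E\big[\varphi(W/|W|);|W|>1/2\big]=\mathcal T_{mc_N}\varphi(p(0))+o(\varepsilon).$$

By Proposition 4.1(a) and Lemma 4.3, outside an event of negligible probability, the vector $\Gamma^{-m}Z_mp(m)/Z_0$ differs from $Rb_0W$ by $O^*(\varepsilon^2)$ in $L^1$. The common factor $Rb_0=1+o(1)$ disappears on normalization. This proves the first claim, and also shows that $\mathbb P(Z_m<Z_0/4)=o(\varepsilon)$. Finally, $\sum_a\mathbb E\bar\mu^a_m(V)\le C\nu(V)\lesssim\varepsilon^4$, so Markov's inequality gives the second claim. ∎

**Proposition 5.2.** *Start from any configuration, translated so that $Y_0=1$. Let $t_1,t_2$ be deterministic generations with $c_Nt_i\to s_i$ and $0<s_1<s_2$. Assign types at time $t_1$, independently of the future displacements.*

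*(a) The state at time $t_1$ is good w.h.p.*

*(b) For every polynomial $\varphi$, $\mathbb E[\varphi(p(t_2))|\mathcal F_{t_1}]-\mathcal T_{s_2-s_1}\varphi(p(t_1))\to0$ in probability.*

*(c) The proportion of individuals of type $a$ at time $t_2$, minus $p_a(t_2)$, tends to $0$ in probability.*

*Proof.* (a) Consider the times $t_*+j\tau$ with $j\le5\Delta^3$. By Lemma 3.1, w.h.p. $|\log Z|\le2\Delta^3$ at all of them. So in at least one of these periods, $Z$ decreases by a factor at most $e$. By Lemma 4.3, (2.6) and Markov's inequality, w.h.p. the sum of $hV$ at the end of every period is at most $L^{-3/4}$ times the value of $Z$ at its start. Hence w.h.p. the state is good at one of these times.

The first such time is a stopping time, and it is $o(1/c_N)$. Divide the time from it to $t_1$ into $O(1/\varepsilon)$ blocks. By Proposition 5.1 and Lemma 3.1, w.h.p. the state is good at the end of every block.

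(b) Divide $[t_1,t_2]$ into blocks. Consider $\mathcal T_{c_N(t_2-t)}\varphi(p(t))$ at their endpoints, stopped at the first state that is not good. The functions $\mathcal T_s\varphi$ stay bounded in a finite-dimensional space, so Proposition 5.1 applies to them uniformly. Each increment has conditional mean $o(\varepsilon)$, and there are $O(1/\varepsilon)$ increments. As in (a), the probability of stopping tends to zero.

(c) Let $m=\lceil2\varepsilon/c_N\rceil$. Condition on a good state at time $t_2-m$, and call this time $0$. By Proposition 4.1(a) and Lemma 4.3, $p(m)-p(0)\to0$ in probability.

Apply Proposition 4.1(b) with $\varphi=\mathbf 1_{[L/3,2L/3]}$ and block length $m-\tau-j_0$. Since $\nu(\varphi)\ge c$, the hypothesis of Lemma 3.2 holds w.h.p. at that time, with $z=cZ_0$. Also $U_m(D)\le Y_me^{-D}\to0$. So w.h.p. all but $o(N)$ individuals of generation $m$ lie in $[y_*,D]\subset B$, where $e^{y_*}=cZ_0\sigma/(L^2\Delta)$.

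On this interval, $Nh/Z_0\ge c\,c_N/\Delta$. By Lemma 4.3 it therefore contains only $o(N)$ irregular individuals. Moreover, the function
$$\varphi=\frac{\Gamma^mZ_0}{Nh}\mathbf 1_{[y_*,D]}$$
is at most $C\Delta c_N^{-1}\mathbf 1_B$, and $N\mu_m^a(\varphi)$ counts the regular individuals of type $a$ in $[y_*,D]$. Apply Proposition 4.1(b) to $\varphi/(C\Delta)$. It shows that the proportion of type $a$ is $p_a(0)R'+o(1)$ in probability, with $R'$ not depending on $a$. Summing over $a$ gives $R'\to1$. ∎

*Proof of Theorems 1.1 and 1.2.* The asymptotics of $c_N$ were obtained in Section 2.3. Fix $0<s_1<\dots<s_r<T$ and an integer $q$. In each generation $\lfloor T/c_N\rfloor-\lfloor s_j/c_N\rfloor$, give every individual an independent uniform label in $[q]$. The type of an individual is the list of the labels along its ancestral line.

In a good state no individual carries more than a fraction $\varepsilon^2$ of $Z$, because $V\ge1$ on $E$ and the weights outside $E$ are negligible. By Proposition 5.2(a) and Chebyshev's inequality, each labeling therefore splits every $p_a$ into $q$ equal parts, up to $o(1)$ in probability.

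By Proposition 5.2(c), the probability that the sample has prescribed types is, up to $o(1)$, the expectation of a monomial in $p(\lfloor T/c_N\rfloor)$. Apply Proposition 5.2(b) successively, going back from one labeling time to the previous one. By the description of $\mathcal T_s$ in Section 2.1 and the Markov property of the coalescent, the types of the sample converge in law to the following array: run the Bolthausen–Sznitman $n$-coalescent, and at each time $s_j$ give its blocks independent uniform labels.

Both for finite $N$ and in the limit, the partitions by equal labels coincide with the $r$ ancestral partitions, except with probability at most $rn^2/q$. Letting $q\to\infty$ completes the proof. ∎

## Appendix A: Proof of Lemma 2.1

For the $N$-BRW, (2.2) is immediate from the hypothesis. Assume (H). Increase $x_0$ if necessary so that it lies inside the support of $f_0$, and set $f_0=0$ to its left. An integrable log-concave function has exponential tails, so $\theta^*=\sup\{\theta:\Lambda(\theta)<\infty\}>0$. Let $f_\theta$ and $q_\theta$ be the probability densities proportional to $e^{\theta x}f$ and $e^{\theta x}f_0$.

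As $\theta\uparrow\theta^*$, both densities concentrate at the upper end of the support, which may be infinite. This is clear if $\theta^*=\infty$. Otherwise $e^{\theta^*x}f_0(x)$ is nondecreasing by log-concavity, so the normalizing constants diverge. Consequently the relative entropies of $f_\theta$ and $q_\theta$ with respect to their untilted versions tend to infinity. The first of these entropies is $H$. Also $H(0+)=0$ and $H'=\theta\Lambda''>0$.

Let $m$ and $s^2$ be the mean and variance of $q_\theta$. Every log-concave density satisfies
$$q_\theta(x)\le Cs^{-1}e^{-c|x-m|/s}\tag{A.1}$$
with universal constants. The integral $\int e^{-\theta(x-m)}q_\theta(x)dx$ is the exponential of the second entropy, so it tends to infinity. By (A.1), this forces $\theta s\ge c$.

On $[x_0,\infty)$ we have $f_\theta\asymp q_\theta$. Below $x_0$, boundedness of $f$ gives $f_\theta(x)\le Cq_\theta(x_0)e^{-\theta(x_0-x)}$. So $f_\theta$ also satisfies (A.1), with other constants. Its mean $m'=\Lambda'(\theta)$ is therefore $m+O(s)$, and its variance is comparable to $s^2$. This proves $\sigma\ge c$ and the bound on $\rho$ in (2.2).

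By these tail and variance bounds, $f_\theta$ gives mass at least $c$ to each of $[m'-Cs,m'-cs]$ and $[m'+cs,m'+Cs]$. The same holds for $q_\theta$, since the mass of $f_\theta$ below $x_0$ tends to zero. Unimodality then gives $q_\theta\ge c/s$ between the two intervals. This is the first bound in (2.3). It also gives $N\ge e^{H}=\int e^{-w}\rho(w)dw\ge ce^{c\sigma}$, so $\sigma\le CL$.

Finally, $e^{-w}\rho(w)$ is proportional to $f(m'+w/\theta)$. For $x_0\le x\le m'$,
$$f(x)\ge c\min(f_0(x_0),f_0(m'))\ge cf(m').$$
Hence $e^{-w}\rho(w)\ge c\rho(0)$ on $[w_0,0]$, where $w_0=\theta(x_0-m')$. Since $1=\int\rho\ge e^{w_0+H}\mathbb P(\xi>x_0)$, we have $w_0\le-L/3$. ∎

## Appendix B: Proof of Lemma 2.2

The argument is standard. We include it because the constants must be uniform in $\rho$. Rescale so that $\sigma=1$ and $J=[0,R]$, where $R\ge c$. Let $S_t$ be the walk, $X$ one of its steps, and $T_0$ the first time it is negative.

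A bounded density with unit variance satisfies $|\hat\rho(\omega)|\le e^{-c\min(\omega^2,1)}$ and $\int|\hat\rho|^2\le C$. With (2.2), Fourier inversion gives $\rho^{*t}\le Ct^{-1/2}$ and the local limit theorem, uniformly in $\rho$. The invariance principle is also uniform. Splitting the walk into halves and using $\mathbb E_0|S_t|^3\le Ct^{3/2}$, we get
$$\rho^{*t}(z)\le Ct/(\sqrt t+|z|)^3.\tag{B.1}$$

*Estimates on the half-line.* Let $v(x)=x+b(2-e^{-\delta x})$. For $x\ge0$ and small $\delta$, (2.2) gives
$$\mathbb E[v(x+X);x+X\ge0]\le v(x)-\tfrac13b\delta^2e^{-\delta x}+C(1+be^{-c/\delta})e^{-cx}.$$
This is at most $v(x)$ if we take $\delta$ small and then $b$ large. Hence
$$\mathbb E_x[1+S_t;T_0>t]\le C(1+x).\tag{B.2}$$
Both $(S_t)_+$ and $\mathbf 1_{T_0>t}$ are increasing functions of the steps, and $\mathbb E_x(S_t)_+\ge c\sqrt t$. Harris's inequality then gives $\mathbb P_x(T_0>t)\le C(1+x)/\sqrt t$.

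For $z\ge0$ we have $\mathbb E(z+X)_+^3\le z^3+C(1+z)$. So (B.2) implies, for every stopping time $\zeta\le t$,
$$\mathbb E_x[S_\zeta^3;T_0>\zeta]\le x^3+Ct(1+x).\tag{B.3}$$
It follows that, for all $r\ge0$,
$$\mathbb P_x(T_0>t,\ |S_t-x|\ge r)\le C(1+x)t/(\sqrt t+r)^3.\tag{B.4}$$
Indeed, for $r\le\sqrt t$ this is the survival bound. For $r>\sqrt t$, use (B.3) if $x\le\sqrt t$, and the third moment of the free walk otherwise. The same estimates hold at the other endpoint and for the reversed walk.

*Upper bound.* For $t\le2$, use (B.1). Otherwise split the path into three pieces of comparable duration. One of them has displacement at least $|x-y|/3$. Apply (B.4) to the first piece and to the reversed last piece, and (B.1) to the middle piece. In each of the three cases the product is at most $Cd(x)d(y)/(\sqrt t+|x-y|)^3$.

*Lower bound.* Take $\tau=\lceil C_0L^2/\sigma^2\rceil$, with the original value of $\sigma$, so that $\tau\asymp R^2$. Bounded values of $R$ occur only in the polymer model. There, (2.3) connects any two points of $J$ with density bounded below in any bounded number of steps exceeding $CR$. As $R\geq c$, this gives the result for a large fixed $C_0$.

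Assume now that $R$ is large, and let $t=\lfloor\delta R^2\rfloor$ with $\delta$ small. We claim that, from any $x\in J$, with probability at least $cd(x)/R$ the walk stays in $J$ up to time $t$ and ends at distance at least $\delta\sqrt t$ from $J^c$.

If $\operatorname{dist}(x,J^c)\ge\sqrt t$, this follows from the invariance principle. By symmetry it remains to treat $x\le\sqrt t$. The process $S_j\mathbf 1_{T_0>j}$ is a submartingale, so
$$\mathbb E_x[S_t;T_0>t]\ge\mathbb E(x+X)_+\ge c(1+x).$$
Paths ending below $\delta\sqrt t$ contribute at most $C\delta(1+x)$ to this expectation. Let $\zeta$ be the first time above $R/2$. By (B.2) and (B.3), paths with $\zeta\le t$ contribute at most
$$CR^{-2}\,\mathbb E_x[S_\zeta^3;\zeta\le t,\,T_0>\zeta]\le C\delta(1+x).$$
The remaining paths end below $R/2$, and the claim follows for small $\delta$.

Apply the claim from $x$, and to the reversed walk from $y$. It remains to show that $Q^{\tau-2t}(z,z')\ge c/R$ when $z$ and $z'$ are at distance at least $\delta\sqrt t$ from $J^c$. Let $j=\lfloor\delta'R^2\rfloor$, with $\delta'$ small in terms of $\delta$. By the invariance principle, with probability at least $c$ the walk from $z$ is alive and within $\sqrt j$ of $z'$ at time $\tau-2t-j$.

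From there, the free density at $z'$ after $j$ steps is at least $c/\sqrt j$, by the local limit theorem. To bound the contribution of paths that leave $J$, split them at time $\lfloor j/2\rfloor$ and apply Kolmogorov's inequality to the first half or to the reversed second half. This contribution is at most $Cj^{-1/2}\,j/(\delta^2t)$. For small $\delta'$ it is less than half of the free density, which proves the bound. ∎
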